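\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\II}{\mathds{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ls}{\lesssim}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\jb}[1]{\langle #1\rangle}
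\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Dom}{Dom}

\title[Stability of the infinite Fermi superfluid]{Nonlinear stability of the infinite Fermi superfluid with zero-range interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bogoliubov--de Gennes equation (BdG) with zero-range attraction is the mean-field model of the BCS--BEC crossover. We study it on $\R^3$ around the homogeneous BCS state, which contains infinitely many particles. For every scattering length and every temperature in the superfluid phase, zero included, we prove that this state is the strict minimizer of the renormalized free energy among Hilbert--Schmidt perturbations, and that it is stable for all times. Each perturbation of finite free energy generates a unique global solution, and the conserved free energy bounds its distance to the BCS state. No cutoff, symmetry or smallness is assumed. The proof adapts the layer decomposition that Hadama and Hong \cite{HH} used for the Hartree equation.
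\end{abstract}

\maketitle

\section{Introduction}

\subsection{The BdG equation for an infinite superfluid}

In mean-field theory, a gas of spin-$\frac12$ fermions with pairing is described by a self-adjoint operator $0\le\Ga\le1$ on $L^2(\R^3;\mathbb C^2)$. The diagonal blocks of $\Ga$ encode the two spin species, and $\Ga_{12}(x,y)$ is the wave function of the Cooper pairs. The evolution is given by
\begin{equation}\label{BdG}
i\partial_t\Ga=[H_D,\Ga],\qquad H_D=\begin{pmatrix}-\Delta-\mu&D\\ \overline D&\Delta+\mu\end{pmatrix},
\end{equation}
where $\mu\in\R$ is the chemical potential and $D=D(t,x)$ is the \emph{pair field}. For a zero-range attraction of scattering length $a$, with $1/a\in\R$, the pair field is tied to $\Ga$ by the Bethe--Peierls condition
\begin{equation}\label{BP}
\Ga_{12}(x,y)=-\frac1{8\pi}D\Big(\frac{x+y}2\Big)\Big(\frac1{|x-y|}-\frac1a\Big)+o(1)\qquad\text{as }|x-y|\to0 .
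\end{equation}
This is the model of Leggett \cite{Leg}, and $1/a=0$ is the unitary gas. Equipped with an energy cutoff, it is widely used to compute solitons and their decay in cold gases \cite{ADPS,CBSDP}.

Fix a temperature $T\ge0$ and a constant $D_0>0$. Write $H_0$ for $H_D$ with $D\equiv D_0$, and set
$$E(p)=\sqrt{(|p|^2-\mu)^2+D_0^2},\qquad K(p)=\frac{E(p)}{\tanh(E(p)/2T)},\qquad f(e)=\frac1{1+\exp(e/T)} .$$
At $T=0$ we read $K=E$ and $f(e)=\II(e<0)$. The \emph{BCS state}
$$\Ga_0=f(H_0)=\tfrac12-\tfrac12K^{-1}H_0$$
is a steady state of \eqref{BdG}--\eqref{BP} precisely when $D_0$ solves the gap equation
\begin{equation}\label{gap}
\frac1{(2\pi)^3}\int_{\R^3}\Big(\frac1{2K(p)}-\frac1{2|p|^2}\Big)dp=-\frac1{8\pi a}.
\end{equation}
The left side is strictly decreasing in $D_0$, so there is at most one solution $D_0>0$. The parameters $(T,\mu,a)$ for which it exists form the superfluid phase. This phase includes $T=0$, $\mu>0$ for every $a$.

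It is natural to ask whether $\Ga_0$ is stable against disturbances that break translation invariance, both energetically and under the nonlinear flow. To our knowledge neither question has been answered, and the flow near $\Ga_0$ has not been constructed.

On the static side, translation-invariant states are well understood \cite{HHSS}, also in the zero-range limit \cite{BHS}. Without that restriction, there are results for the Hubbard model on finite lattices \cite{BLS} and, in the continuum, for temperatures near the critical one \cite{FHSS,DGHL,FHO}. On the dynamical side, Benedikter, Sok and Solovej \cite{BSS} proved global well-posedness for finitely many particles and potentials with at most Coulomb-type singularities. At positive density, Frank, Hainzl, Schlein and Seiringer \cite{FHScS} controlled the order parameter for all times, for translation-invariant data near the critical temperature and regular potentials.

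More is known in the absence of pairing. Lewin and Sabin \cite{LS} proved global well-posedness and orbital stability for the Hartree equation around homogeneous gases, using the Lieb--Thirring inequality of \cite{FLLS}. Singular interactions were reached by Chen, Hong and Pavlovi\'c \cite{CHP} at zero temperature and by Hadama and Hong \cite{HH} at positive temperature. In the three-dimensional results the interaction is repulsive and the relative entropy is finite. Here the interaction is attractive, and the relative entropy is infinite as soon as $D\not\equiv D_0$.

\subsection{Statement of the main result}

We identify operators with their kernels, and write $\|\cdot\|_2$ both for the $L^2$ norm and for the norm of the Hilbert--Schmidt class $\FS^2$. For $0<\lm<1$ let
$$\nu(\lm)=T\log\frac{1-\lm}{\lm},\qquad \Pi_\lm=\II(H_0<\nu(\lm)),\qquad M_\lm=|H_0-\nu(\lm)| .$$
The \emph{layers} of $\Ga$ are the operators $Q_\lm=\II(\Ga>\lm)-\Pi_\lm$. They satisfy $Q:=\Ga-\Ga_0=\int_0^1Q_\lm\,d\lm$. For a family $X=(X_\lm)$ of self-adjoint operators we put
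$$\|X\|_\X^2=\int_0^1\|M_\lm^{1/2}X_\lm\|_2^2\,d\lm ,$$
and we define the relative entropy by $\CH(\Ga)=\|Q_\bullet\|_\X^2$. For matrices, this is the usual expression $\Tr H_0Q-T(S(\Ga)-S(\Ga_0))$, where $S$ is the fermionic entropy.

Let $A=-\Delta_x-\Delta_y$ act entrywise on kernels, and let $\tau X(x)=X(x,x)$. Fix $m\ge2(|\mu|+D_0)$ with $\sqrt{m/2}\ge1+1/|a|$. The singularity that \eqref{BP} attaches to $g=D-D_0$ is carried by
$$B_g=-(A+m)^{-1}W_g,\qquad W_g=\begin{pmatrix}0&g\\ \bar g&0\end{pmatrix},$$
where $g$ stands for the multiplication operator, with kernel $\tau^*g=g(x)\delta(x-y)$.

\begin{definition}[Free energy space]
A self-adjoint operator $0\le\Ga\le1$ belongs to $\CK$ if, for some $g\in H^{1/2}(\R^3)$,
$$\CN(\Ga):=\|Q_\bullet-B_g\|_\X^2+\|Q\|_2^2+\|g\|_{H^{1/2}}^2<\infty .$$
The function $g$ is then unique (Lemma \ref{lem:G}), and $D=D_0+g$ is the pair field of $\Ga$. The three norms above define the metric of $\CK$.
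\end{definition}

Formally, the free energy of $\Ga$ relative to $\Ga_0$ is $\CH(\Ga)-b\|\tau Q_{12}\|_2^2$, with an infinitesimal coupling constant $b$. To renormalize it, let $\chi_\ep=e^{-\ep A/2}$, so that $\chi_\ep X=e^{\ep\Delta/2}Xe^{\ep\Delta/2}$, and set
$$\frac1{b_\ep}=\frac1{(2\pi)^3}\int_{\R^3}\frac{e^{-2\ep|k|^2}}{2|k|^2}dk-\frac1{8\pi a}.$$
For a family $X$ with mean $\overline X=\int_0^1X_\lm d\lm$ let
\begin{equation}\label{Fep}
\CF_\ep(X,g)=\|X\|_\X^2+2\re\jb{g,\tau\chi_\ep\overline X_{12}}+b_\ep^{-1}\|g\|_2^2 .
\end{equation}
The minimum over $g$ is $\|X\|_\X^2-b_\ep\|\tau\chi_\ep\overline X_{12}\|_2^2$. The \emph{renormalized free energy} of $\Ga\in\CK$ is
$$\CF(\Ga)=\lim_{\ep\to0}\CF_\ep(\chi_\ep Q_\bullet,g).$$
We show in Section \ref{sec:ren} that this limit exists and that $|\CF|\ls\CN$.

By \eqref{gap}, the kernel $(\Ga_0)_{12}$ satisfies \eqref{BP} with $D_0$. Hence \eqref{BP} is a condition on $\alpha:=Q_{12}$ alone. Its precise form is membership in the domain of the two-body point interaction $A_a$, which is recalled in Section \ref{sec:point}.

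\begin{definition}[Solution]
A solution on an interval $I\ni0$ is a map $\Ga:I\to\CK$, with $\CN(\Ga(t))$ locally bounded and $g(t)$ measurable, such that
\begin{enumerate}
\item $\Ga(t)=U_g(t)\Ga(0)U_g(t)^*$, where $U_g$ is the propagator of $H_0+W_{g(t)}$;
\item $\int\zeta(t)\alpha(t)dt\in\Dom(A_a)$ for all smooth $\zeta$ with compact support in the interior of $I$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let $T\ge0$, $\mu\in\R$ and $1/a\in\R$, and suppose that $D_0>0$ solves \eqref{gap}. There is a constant $C=C(T,\mu,a)$ for which the following statements hold.
\begin{enumerate}
\item[$(i)$] (Energetic stability) Every $\Ga\in\CK$ satisfies $\CF(\Ga)\ge0$ and
\begin{equation}\label{coer}
\begin{aligned}
\|\Ga-\Ga_0\|_{\FS^6}+\|\nabla D\|_{H^{-1/2}}&\le C\CF(\Ga)^{1/2},\\
\big\||D|-D_0\big\|_{2}&\le C\big(\CF(\Ga)^{1/2}+\CF(\Ga)\big).
\end{aligned}
\end{equation}
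In particular, $\Ga_0$ is the only minimizer of $\CF$ on $\CK$.
\item[$(ii)$] (Global dynamics) For every $\Ga_\ini\in\CK$ there is a unique solution on $\R$ with $\Ga(0)=\Ga_\ini$. The map $(t,\Ga_\ini)\mapsto\Ga(t)$ is continuous from $\R\times\CK$ to $\CK$, and $\CF(\Ga(t))=\CF(\Ga_\ini)$ for all $t$.
\item[$(iii)$] (Stability for all times) With $\CF_\ini=\CF(\Ga_\ini)$, this solution satisfies
$$\sup_{t\in\R}\Big(\|\Ga(t)-\Ga_0\|_{\FS^6}+\|\nabla D(t)\|_{H^{-1/2}}+\big\||D(t)|-D_0\big\|_2\Big)\le C\big(\CF_\ini^{1/2}+\CF_\ini\big).$$
\end{enumerate}
\end{theorem}

\begin{remark}
$(i)$ The data may be pure or mixed, large, and spin-imbalanced. Every $g\in H^{1/2}$ occurs as the field of some state in $\CK$ (Remark \ref{rem:ex}), so $D$ may have zeros.\\
$(ii)$ The free energy controls $\nabla D$ and $|D|-D_0$, but we obtain no uniform bound on $\|D-D_0\|_2$. The same happens for the Gross--Pitaevskii equation, and $\CK$ is the analogue of the space $1+H^1$ used there \cite{BS}. For $\CN(\Ga(t))$ we prove only an exponential bound. We make no claim about convergence as $t\to\infty$.
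\end{remark}

\subsection{Ideas of proof}

Two ideas come from \cite{HH}. The first is to cut a thermal state into zero-temperature layers, as in \cite{LS}, and to split each layer at a frequency adapted to its own Fermi level. The second is to regard the local field as the unknown, let it drive the state through the linear propagator, and estimate it by Strichartz inequalities.

We use the layers to renormalize. For a projection, the relative energy is the square of a weighted Hilbert--Schmidt norm, so $\CH$ is a quadratic form in $Q_\bullet$. Moreover, all layers carry the \emph{same} ultraviolet tail $B_g$. One can therefore remove the divergence by completing a square. The frequency splitting then shows that the tail can be smoothed by a unitary conjugation, with convergence of the free energy.

Stability comes from a second square. The entropy inequality of \cite{FHSS} bounds $\CH$ below by $\|K^{1/2}Q\|_2^2$ and a remainder. The gap equation says exactly that the counterterm completes this to $\|K^{1/2}Q+\frac12K^{-1/2}W_g\|_2^2$. Since $Q$ is self-adjoint, this expression controls $\nabla D$, and together with the remainder it controls $|D|$. A similar comparison between pairs in motion and pairs at rest appears in the linear theory of the critical temperature \cite{HRS}.

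For the dynamics, the pair field takes the place of the density in \cite{HH}. We prove space-time estimates for it, which give uniqueness. Solutions are obtained as limits of cutoff flows. The weak limit could lose energy, but we show that the loss over a time $t$ is $O(t^2)$, and this forces conservation.

\subsection{Outline of the paper}
Section \ref{sec:prel} collects notation and linear facts. Section \ref{sec:free} constructs $\CF$ and proves Theorem \ref{main}$(i)$. Section \ref{sec:lin} contains the estimates for the pair field, and Section \ref{sec:uniq} derives uniqueness from them. The proof is completed in Section \ref{sec:glob}.

\section{Preliminaries}\label{sec:prel}

Implicit constants may depend on $T,\mu,a$, but not on $\ep$ or $\lm$. Inner products are antilinear in the first argument.

\subsection{Operator spaces}
The Fourier variables of a kernel on $\R^6$ are $(p,q)$. We set $\xi=p+q$ and $k=(p-q)/2$, so that $A=|p|^2+|q|^2=\frac12|\xi|^2+2|k|^2$. With the unitary Fourier transform,
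$$\widehat{\tau X}(\xi)=(2\pi)^{-3/2}\int\widehat X\,dk,\qquad \widehat{\tau^*g}(p,q)=(2\pi)^{-3/2}\hat g(\xi).$$
All our Fourier multipliers are even, so they act on $\widehat X$ as functions of $p$ from the left and of $q$ from the right. We write $K_+=K(p)+K(q)$ and $E_+=E(p)+E(q)$. Both $K$ and $E$ are comparable to $\jb p^2$ and differ from $|p|^2$ by a bounded function.

For $2\le r\le6$ let
$$\|X\|_{(r)}=\|X\|_{L^r_xL^2_y}+\|X\|_{L^r_yL^2_x},$$
and let $\|\cdot\|_{(r)'}$ be the norm of $L^{r'}_xL^2_y+L^{r'}_yL^2_x$. The Sobolev and H\"older inequalities give $\|X\|_{(r)}\ls\|X\|_{H^1(\R^6)}$ and
\begin{equation}\label{holder}
\|gX\|_{(r)'}+\|Xg\|_{(r)'}\ls\|g\|_{L^s}\|X\|_{(\rho)}\qquad\text{if }\tfrac1s+\tfrac1\rho=\tfrac1{r'} .
\end{equation}
We also use the Kato--Seiler--Simon inequality $\|g(x)c(-i\nabla)\|_{\FS^r}\ls\|g\|_{L^r}\|c\|_{L^r}$ for $r\ge2$ \cite[Theorem 4.1]{Sim}.

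\subsection{The point interaction}\label{sec:point}
For $\ep\ge0$ put $G_\ep=\chi_\ep(A+m)^{-1}\tau^*$ and $G=G_0$. Define the Fourier multipliers
$$\Theta_\ep=b_\ep^{-1}-\tau\chi_\ep G_\ep\quad(\ep>0),\qquad\Theta_0(\xi)=\frac1{8\pi}\Big(\sqrt{\tfrac14|\xi|^2+\tfrac m2}-\frac1a\Big).$$

\begin{lemma}\label{lem:G}
$(i)$ For small $\ep$ we have $b_\ep>0$ and $c_1\le\Theta_\ep\ls\jb\xi$, where $c_1=\frac1{16\pi}$. Moreover $\Theta_\ep\to\Theta_0$ pointwise, and $\inf\{\Theta_\ep(\xi):|\xi|\ge L,\ \ep\le1/L\}\to\infty$ as $L\to\infty$.\\
$(ii)$ We have $\|Gg\|_2\ls\|g\|_2$ and $\|Gg\|_{(6)}\ls\|g\|_{L^3}$, and $Gg\in H^1(\R^6)$ only if $g=0$. If $h$ is a Schwartz function, then $Gh\in C_0(\R^3_x;L^2_y)$, and likewise with $x$ and $y$ exchanged.
\end{lemma}

\begin{proof}
We have $\Theta_\ep=-\frac1{8\pi a}+I_\ep+J_\ep$, where
$$I_\ep=\int e^{-2\ep|k|^2}\Big(\frac1{2|k|^2}-\frac1{A+m}\Big)\frac{dk}{(2\pi)^3},\qquad J_\ep=(1-e^{-\ep|\xi|^2/2})\int\frac{e^{-2\ep|k|^2}}{A+m}\frac{dk}{(2\pi)^3}.$$
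The function $I_\ep$ increases with $|\xi|$, and it increases to $\Theta_0+\frac1{8\pi a}$ as $\ep\downarrow0$. Also $0\le J_\ep\ls\ep^{-1/2}\min(\ep|\xi|^2,1)$. This gives $(i)$.

The function $(A+m)^{-1}$ is square integrable in $k$, whereas $(A+m)^{-1/2}$ is not. This proves the statements about $L^2$ and $H^1$. The Green function $\mathcal G$ of $A+m$ on $\R^6$ is $O(|\cdot|^{-4}e^{-c|\cdot|})$, so $\|\mathcal G(z,\cdot)\|_{L^2(\R^3)}\ls|z|^{-5/2}e^{-c|z|}$. Since $Gg(x,y)=\int\mathcal G(z,y-x+z)g(x-z)dz$, the remaining claims follow from the Hardy--Littlewood--Sobolev inequality and dominated convergence.
\end{proof}

As in \cite{DFT}, the point interaction is defined by
$$\Dom(A_a)=\{\alpha=\phi-Gg:\ \phi\in H^2(\R^6),\ g\in H^{3/2},\ \tau\phi=-\Theta_0g\},\qquad A_a\alpha=A\alpha+\tau^*g .$$
We call $g$ the charge of $\alpha$. Since $(A_a+m)\alpha=(A+m)\phi$, the operator $A_a+m$ has the bounded positive inverse $(A+m)^{-1}+G\Theta_0^{-1}G^*$. Thus $A_a$ is self-adjoint. Expanding $Gg$ near the diagonal turns the condition $\tau\phi=-\Theta_0g$ into \eqref{BP}.

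\subsection{Strichartz estimates and the propagator}
Let $\theta(r)=\frac34-\frac3{2r}$. If $S$ is one of the operators $\pm\Delta_x\pm\Delta_y$, then the Strichartz estimates \cite{KT} and Minkowski's inequality give, as in \cite{CHP},
\begin{equation}\label{str}
\|e^{-itS}X\|_{L_t^{1/\theta(r)}(r)}\ls\|X\|_2,\qquad2\le r\le6 .
\end{equation}

Set $H_*=\operatorname{diag}(-\Delta,\Delta)$ and $\Pi_*=\operatorname{diag}(0,1)$. Then $H_0-H_*$ is bounded, and $\Ga^\flat:=\Ga_0-\Pi_*$ is a multiplier of size $O(\jb p^{-2})$.

\begin{lemma}\label{lem:U}
Let $g\in L^\infty_{\rm loc}(\R;L^3)$. For each $v_0\in L^2$, the equation $i\partial_tv=(H_0+W_g)v$ has a unique weak solution $v\in L^\infty_{\rm loc}(\R;L^2)$ with $v(0)=v_0$. It is given by a strongly continuous unitary propagator $U_g(t)$.
\end{lemma}

\begin{proof}
On an interval $I$ we have $\|W_gv\|_{L^2L^{6/5}}\le|I|^{1/2}\|g\|_{L^\infty L^3}\|v\|_{L^\infty L^2}$. The endpoint Strichartz estimate for $H_*$ therefore gives uniqueness, and existence in $CL^2\cap L^2L^6$ by contraction. In this class $\frac d{dt}\|v\|_2^2=2\im\jb{v,W_gv}=0$, and the equation can be solved in both time directions.
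\end{proof}

Consequently $\Ga(t)=U_g(t)\Ga(0)U_g(t)^*$ satisfies, in the sense of distributions,
\begin{equation}\label{sys}
\begin{gathered}
i\partial_t\alpha=A\alpha+\tau^*g+N_{12},\qquad i\partial_tQ_{jj}=(-1)^j[\Delta,Q_{jj}]+N_{jj},\\
N=[H_0-H_*,Q]+[W_g,\Ga^\flat+Q].
\end{gathered}
\end{equation}
The source $\tau^*g$ is the upper right block of $[W_g,\Pi_*]$.

\section{Renormalized free energy}\label{sec:free}

\subsection{Layers and relative entropy}
Since $M_\lm$ is injective, an operator $X_\lm$ with $M_\lm^{1/2}X_\lm\in\FS^2$ has a measurable kernel $\widehat X_\lm$. Let $\X$ be the real Hilbert space of families of Hermitian kernels with $\|X\|_\X<\infty$. Testing against smooth finite-rank operators gives the following fact.
\begin{enumerate}
\item[(W)] Suppose that $X^n$ is bounded in $\X$, and that the operators $X^n_\lm$ are uniformly bounded and converge weakly to $X_\lm$ for a.e.\ $\lm$. Then $X\in\X$ and $X^n\rightharpoonup X$ in $\X$.
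\end{enumerate}

There is a rotation $\CO(p)=1+O(\jb p^{-2})$ such that $\CO^*H_0\CO=\operatorname{diag}(E,-E)$. Let $\eta_\lm=\II(|p|^2\le L\jb\nu)$, where $\nu=\nu(\lm)$ and $L$ is a large constant. Then
\begin{equation}\label{split}
M_\lm\ls\jb\nu\jb p^2,\qquad M_\lm\gtrsim\jb\nu(1-\eta_\lm),\qquad|\Pi_\lm-\Pi_*|\ls\omega_\lm:=\eta_\lm+\jb p^{-2}.
\end{equation}
Every power of $\jb\nu$ is integrable on $(0,1)$.

The next inequality is due to Frank, Hainzl, Seiringer and Solovej \cite[Lemma 1]{FHSS}. We derive it from our definition of $\CH$. Put $\Lambda(\Ga)=\Ga(1-\Ga)-\Ga_0(1-\Ga_0)$.

\begin{lemma}\label{lem:klein}
Let $c_0=4T/3$ if $T>0$, and $c_0=4D_0$ if $T=0$. For all $0\le\Ga\le1$,
$$\CH(\Ga)\ge\|K^{1/2}Q\|_2^2+c_0\|\Lambda(\Ga)\|_2^2 .$$
\end{lemma}

\begin{proof}
\textbf{(Step 1. Scalars)} For $x\in[0,1]$ and $|e|\ge D_0$ define
$$s(x,e)=\int_0^1|e-\nu(\lm)|\,\big|\II(x>\lm)-\II(e<\nu(\lm))\big|\,d\lm .$$
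Write $y=f(e)$, and let $K_e=e/\tanh(e/2T)$, or $K_e=|e|$ if $T=0$. We claim that
\begin{equation}\label{scalar}
s(x,e)\ge|\Psi(x,e)|^2,\qquad\Psi(x,e):=\Big(K_e^{1/2}(x-y),\ c_0^{1/2}\big(x(1-x)-y(1-y)\big)\Big).
\end{equation}
For $T=0$ this follows from $s=|e|(x-y)^2+|e|x(1-x)$. For $T>0$ put $u=1-2x$, $v=1-2y$ and $\Phi(z)=\sum_{n\ge1}\frac{z^n}{2n(2n-1)}$. Then $s/T$ is the binary relative entropy, and
$$s/T=\Phi'(v^2)(u-v)^2+\big[\Phi(u^2)-\Phi(v^2)-\Phi'(v^2)(u^2-v^2)\big].$$
Since $4T\Phi'(v^2)=K_e$ and $\Phi''\ge\frac16$, the claim follows.

\textbf{(Step 2. Operators)} Partition $\{|e|\ge D_0\}$ into intervals $J$ of length $\delta$, and let $\II_J=\II_J(H_0)$. Let $e_J(x)$ be the point of $\overline J$ nearest to $\nu(x)$. For $\nu(\lm)\notin\overline J$, the projection $\Pi_\lm$ equals $0$ or $1$ on the range of $\II_J$. Apply the spectral theorem for $\Ga$ to each vector of an orthonormal basis of that range. This gives
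$$\CH(\Ga)\ge\sum_J\int_0^1\operatorname{dist}(\nu(\lm),J)\|Q_\lm\II_J\|_2^2\,d\lm=\sum_J\big\|s(\Ga,e_J(\Ga))^{1/2}\II_J\big\|_2^2\ge\Big\|\sum_J\Psi(\Ga,e_J(\Ga))\II_J\Big\|_2^2 .$$
The function $\Psi$ is locally Lipschitz in $e$, uniformly in $x$. Let $\psi$ lie in a bounded spectral subspace of $H_0$. The last sum, applied to $\psi$, differs from $(QK^{1/2}\psi,c_0^{1/2}\Lambda(\Ga)\psi)$ by $O(\delta)\sum_J\|\II_J\psi\|=O(\delta^{1/2})$. Now let $\delta\to0$ and use the weak lower semicontinuity of the Hilbert--Schmidt norm.
\end{proof}

\subsection{Removing the divergence}\label{sec:ren}
Let $\Y=\X\times\FS^2\times L^2(\R^3)$, where the second factor consists of self-adjoint operators.

\begin{lemma}\label{lem:ren}
For small $\ep\ge0$ there are quadratic forms $\mathfrak s_\ep$ on $\Y$ with the following properties.
\begin{enumerate}
\item[$(i)$] If $\ep>0$, $g\in L^2$, and $X\in\X$ is a bounded family of operators with $\overline X\in\FS^2$, then
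$$\CF_\ep(X,g)=\mathfrak s_\ep(X-\chi_\ep B_g,\overline X,g)+\jb{g,\Theta_\ep g}.$$
\item[$(ii)$] The operators representing $\mathfrak s_\ep$ are uniformly bounded. As $\ep\to0$ they converge strongly to the operator representing $\mathfrak s_0$.
\item[$(iii)$] For some constant $C_1$ we have $\mathfrak s_\ep(R,Q,g)+\frac{c_1}2\|g\|_2^2+C_1\|Q\|_2^2\gtrsim\|(R,Q,g)\|_\Y^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a Hermitian kernel $X$ put $\beta(X)=(\CO^*X\CO)_{12}$. In the eigenbasis of $H_0$, the weight of $|\widehat{\beta(X)}|^2$ in $\|M_\lm^{1/2}X\|_2^2$ is $|E(p)-\nu|+|E(q)+\nu|$. This number lies between $E_+$ and $E_++2|\nu|$. Hence
$$\|M_\lm^{1/2}X\|_2^2=\|E_+^{1/2}\beta(X)\|_2^2+\mathfrak b_\lm(X),$$
where $\mathfrak b_\lm$ is a non-negative quadratic form. If $\CO^*X\CO$ is off-diagonal, then $\mathfrak b_\lm(X)\le2|\nu|\,\|\beta(X)\|_2^2$.

Let $u=G_\ep g$ and $\widetilde B=\CO(\chi_\ep B_g)\CO^*$, so that $\beta(\widetilde B)=-u$. Since $\CO-1=O(\jb p^{-2})$ is square integrable, we have
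\begin{equation}\label{rot}
\|\chi_\ep B_g-\widetilde B\|_{H^1(\R^6)}\ls\|g\|_2,\qquad\|\tau\chi_\ep(Q_{12}-\beta(Q))\|_2\ls\|Q\|_2 .
\end{equation}
The multiplier $w=A+m-E_+$ is bounded, and it is non-negative by the choice of $m$. With $\widetilde R=R+\chi_\ep B_g-\widetilde B$, define
\begin{align*}
\mathfrak s_\ep(R,Q,g)={}&\int_0^1\Big(\|E_+^{1/2}\beta(\widetilde R_\lm)\|_2^2+\mathfrak b_\lm(\widetilde R_\lm+\widetilde B)\Big)d\lm+2\re\jb{g,\tau\chi_\ep(Q_{12}-\beta(Q))}\\
&+\|w^{1/2}(\beta(Q)+u)\|_2^2-\|w^{1/2}\beta(Q)\|_2^2 .
\end{align*}

In the situation of $(i)$ we have $\widetilde R_\lm+\widetilde B=X_\lm$, and therefore
$$\|E_+^{1/2}\beta(X_\lm)\|_2^2=\|E_+^{1/2}\beta(\widetilde R_\lm)\|_2^2-2\re\jb{E_+u,\beta(X_\lm)}-\jb{u,E_+u}.$$
Because $E_+\ge2D_0$, the kernels $\beta(X_\lm)$ are integrable in $\lm$ with values in $L^2$, and their mean is $\beta(\overline X)$. Integrating in $\lm$ and inserting $E_+u=\chi_\ep\tau^*g-wu$ gives $(i)$.

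By \eqref{rot}, the form $\mathfrak s_\ep$ is assembled from fixed bounded operators and from $\chi_\ep$. The latter is a self-adjoint contraction on $\X$ and on $\FS^2$, and it tends strongly to the identity. This proves $(ii)$.

For $(iii)$, call the integral term $\mathcal P$. The bound on $\mathfrak b_\lm(\widetilde B)$ and \eqref{rot} give $\|R\|_\X^2\le4\mathcal P+C\|g\|_2^2$. The other terms add up to at least $-\frac{c_1}4\|g\|_2^2-C\|Q\|_2^2$. Since $\mathcal P\ge0$, this proves $(iii)$.
\end{proof}

We set
$$\CE_\ep(R,Q,g)=\mathfrak s_\ep(R,Q,g)+\jb{g,\Theta_\ep g}+C_1\|Q\|_2^2 .$$
By Lemmas \ref{lem:G} and \ref{lem:ren},
\begin{equation}\label{equiv}
\CE_\ep(R,Q,g)\sim\|R\|_\X^2+\|Q\|_2^2+\jb{g,\Theta_\ep g}.
\end{equation}
Moreover, $\CE_\ep$ is the sum of the non-negative form in $(iii)$ and the non-negative form $\jb{g,(\Theta_\ep-\frac{c_1}2)g}$. The first converges strongly, and the symbol of the second converges pointwise. Hence
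\begin{equation}\label{lsc}
z^\ep\rightharpoonup z\text{ in }\Y\quad\Longrightarrow\quad\CE_0(z)\le\liminf_{\ep\to0}\CE_\ep(z^\ep).
\end{equation}

For $\Ga\in\CK$ write $R=Q_\bullet-B_g$. Lemma \ref{lem:ren} and dominated convergence give
\begin{equation}\label{conv}
\left.\begin{aligned}X^\ep-\chi_\ep B_g&\to R&&\text{in }\X\\ \overline{X^\ep}&\to Q&&\text{in }\FS^2\end{aligned}\right\}\quad\Longrightarrow\quad\CF_\ep(X^\ep,g)\to\CE_0(R,Q,g)-C_1\|Q\|_2^2 .
\end{equation}
Taking $X^\ep=\chi_\ep Q_\bullet$, we see that $\CF(\Ga)$ exists and is continuous on $\CK$, and that
\begin{equation}\label{FN}
\CF(\Ga)+C_1\|Q\|_2^2=\CE_0(R,Q,g)\sim\CN(\Ga).
\end{equation}

\subsection{Approximation by states of finite entropy}
The family $\chi_\ep Q_\bullet$ need not consist of the layers of a state. We therefore smooth the singularity by a unitary conjugation instead.

\begin{lemma}\label{lem:dress}
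Let $\Ga\in\CK$ have the field $g$. There are unitary operators $V_\ep$ with $\|V_\ep-1\|_2\to0$ such that $\Ga^\ep=V_\ep\Ga V_\ep^*$ satisfies
$$\CH(\Ga^\ep)<\infty,\qquad\|Q^\ep-Q\|_2\to0,\qquad\CF_\ep(Q^\ep_\bullet,g)\to\CF(\Ga).$$
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\|g\|_{H^{1/2}}$. Let
$$z=(1-\chi_\ep)Gg,\qquad Z=\begin{pmatrix}0&z\\-z^*&0\end{pmatrix},\qquad V_\ep=e^Z=1+Y .$$
Then $[Z,\Pi_*]=\chi_\ep B_g-B_g$ and $\|Y\|_2\le\|Z\|_2\to0$. In particular $\|Q^\ep-Q\|_2\to0$.

The kernel of $\jb pZ$ is dominated by a constant times $(1-\chi_\ep)(|\hat g(\xi)|+|\hat g(-\xi)|)\jb q^{-1}$. The function with Fourier transform $|\hat g|$ lies in $H^{1/2}\subset L^3$, and $\jb\nabla^{-1}$ maps $L^2$ to $L^6$. Thus $\jb pZ$ is uniformly bounded, and it tends strongly to $0$ by dominated convergence. For the same reason $\jb pB_g$ is bounded. The kernel bound also shows that $\|\jb pZ\omega_\lm\|_2\ls\jb\nu^{1/4}$, and that this norm tends to $0$.

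Fix $\lm$, and write $P=\II(\Ga>\lm)=\Pi_*+X$. Expanding $V_\ep PV_\ep^*$ gives $Q^\ep_\lm-\chi_\ep B_g=R_\lm+\mathcal Z_\lm$, where
$$\mathcal Z_\lm=ZX+XY^*+(Y-Z)P+\Pi_*(Y-Z)^*+YPY^* .$$
We have $Y=Z\varphi_1(Z)$ and $Y-Z=Z\varphi_2(Z)Z$ with bounded functions $\varphi_j$. By \eqref{split}, after multiplication by $M_\lm^{1/2}$ the last three terms have Hilbert--Schmidt norm $O(\jb\nu^{1/2}\|Z\|_2)$.

For the second term, write $X=R_\lm+(\Pi_\lm-\Pi_*+B_g)$. The operator $M_\lm^{1/2}(\Pi_\lm-\Pi_*+B_g)$ has norm $O(\jb\nu^{1/2})$. Hence
$$\|M_\lm^{1/2}XY^*\|_2\ls\big(\|M_\lm^{1/2}R_\lm\|_2+\jb\nu^{1/2}\big)\|Z\|_2 .$$

For the first term we split at the frequency of the layer:
$$X=\big(\Pi_\lm-\Pi_*+\eta_\lm Q_\lm\big)+(1-\eta_\lm)(R_\lm+B_g)=:\omega_\lm X'+X'' .$$
By \eqref{split}, the operator norm of $X'$ is $O(1)$, and $\|X''\|_2\ls\jb\nu^{-1/2}\|M_\lm^{1/2}R_\lm\|_2+1$. Therefore
$$\|M_\lm^{1/2}ZX\|_2\ls\jb\nu^{1/2}\big(\|\jb pZ\omega_\lm\|_2+\|\jb pZX''\|_2\big).$$

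Altogether, $\|M_\lm^{1/2}\mathcal Z_\lm\|_2$ tends to $0$ for a.e.\ $\lm$, and it is dominated by a multiple of $\jb\nu^{3/4}+\|M_\lm^{1/2}R_\lm\|_2\in L^2(0,1)$. So $Q^\ep_\bullet-\chi_\ep B_g\to R$ in $\X$. Since $\chi_\ep B_g\in H^1(\R^6)$, we have $\CH(\Ga^\ep)<\infty$, and \eqref{conv} completes the proof.
\end{proof}

\begin{remark}\label{rem:ex}
Take any $g\in H^{1/2}$ and $z=-Gg$. The same bounds show that $e^Z\Ga_0e^{-Z}$ belongs to $\CK$ and has the pair field $D_0+g$.
\end{remark}

\subsection{Coercivity}
We write $K_+^{-1}W_g$ for the operator with kernel $\widehat{W_g}/K_+$.

\begin{proposition}\label{prop:coer}
Every $\Ga\in\CK$ satisfies
\begin{equation}\label{square}
\CF(\Ga)\ge\tfrac12\big\|K_+^{1/2}(Q+K_+^{-1}W_g)\big\|_2^2+\jb{g,\Xi g}+c_0\|\Lambda(\Ga)\|_2^2,
\end{equation}
where
$$\Xi(\xi)=\frac1{(2\pi)^3}\int\frac{(K(p)-K(q))^2}{4K(p)K(q)K_+}\,dk\gtrsim\frac{|\xi|^2}{\jb\xi}.$$
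\end{proposition}

\begin{proof}
\textbf{(Step 1. Completing the square)} Let $\ep>0$ and $g'\in L^2$, and let $\Ga'$ be a state with $\CH(\Ga')<\infty$. Self-adjointness gives $\|K^{1/2}Q'\|_2^2=\frac12\|K_+^{1/2}Q'\|_2^2$. The cross term in \eqref{Fep} equals $\jb{\chi_\ep W_{g'},Q'}$. Thus Lemma \ref{lem:klein} yields
\begin{equation}\label{squarep}
\CF_\ep(Q'_\bullet,g')\ge\tfrac12\big\|K_+^{1/2}(Q'+K_+^{-1}\chi_\ep W_{g'})\big\|_2^2+\jb{g',\Xi_\ep g'}+c_0\|\Lambda(\Ga')\|_2^2,
\end{equation}
where
$$\Xi_\ep=\Theta_\ep+\int\chi_\ep^2\Big(\frac1{A+m}-\frac1{K_+}\Big)\frac{dk}{(2\pi)^3}.$$
The last integrand is $O((A+1)^{-2})$. So $\Xi_\ep-\Theta_\ep$ is uniformly bounded and converges pointwise. Apply \eqref{squarep} to the states of Lemma \ref{lem:dress}, with $g'=g$, and let $\ep\to0$. By weak lower semicontinuity we obtain \eqref{square}, with $\Xi$ replaced by
$$\Xi_0=-\frac1{8\pi a}+\int\Big(\frac1{2|k|^2}-\frac1{K_+}\Big)\frac{dk}{(2\pi)^3}=\int\Big(\frac1{2K(k)}-\frac1{K_+}\Big)\frac{dk}{(2\pi)^3}.$$
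The second equality is the gap equation \eqref{gap}.

\textbf{(Step 2. The symbol)} For fixed $\xi$, the second difference $K(p)^{-1}+K(q)^{-1}-2K(k)^{-1}$ is $O(|k|^{-4})$. Its integral in $k$ vanishes. Indeed, insert the factor $e^{-\delta|k|^2}$ and move the difference onto it; the result is $O(\delta^{1/2})$. We may therefore replace $\frac1{2K(k)}$ by $\frac1{4K(p)}+\frac1{4K(q)}$, which shows that $\Xi_0=\Xi$.

The derivative of $K$ with respect to $|p|^2$ tends to $1$ at infinity, and $|p|^2-|q|^2=2k\cdot\xi$. Hence, for a large constant $L'$,
$$\Xi(\xi)\gtrsim\int_{|k|\ge L'\jb\xi}\frac{(k\cdot\xi)^2}{|k|^6}dk\gtrsim\frac{|\xi|^2}{\jb\xi}.\qedhere$$
\end{proof}

We have $\|K_+^{-1}W_g+B_g\|_{H^1(\R^6)}\ls\|g\|_2$. So \eqref{square}, \eqref{FN} and Lemma \ref{lem:G} imply
\begin{equation}\label{six}
\|Q-B_g\|_{H^1(\R^6)}+\|Q\|_{(6)}\ls\CN(\Ga)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}$(i)$]
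Write $\CF=\CF(\Ga)$. Proposition \ref{prop:coer} gives $\CF\ge0$ and $\|\nabla g\|_{H^{-1/2}}^2\ls\CF$. Split $g=g_l+g_h$ at the frequency $|\xi|=1$. Then
\begin{equation}\label{lh}
\|g_l\|_{L^6}+\|g_l\|_{L^\infty}+\|g_h\|_2\ls\CF^{1/2}.
\end{equation}

Let $Y=Q+\frac12K^{-1}W_g$. The kernel of $K^{1/2}(\frac12K^{-1}W_g-K_+^{-1}W_g)$ is $\widehat{W_g}$ times $(K(q)-K(p))/(2K(p)^{1/2}K_+)$. The square of this factor is at most the integrand of $\Xi$. Thus \eqref{square} gives $\|Y\|_2\ls\|K^{1/2}Y\|_2\ls\CF^{1/2}$. By the Kato--Seiler--Simon inequality and \eqref{lh},
$$\|Q\|_{\FS^6}\ls\|Y\|_2+\|g_l\|_{L^6}+\|g_h\|_2\ls\CF^{1/2}.$$

It remains to bound $|D|-D_0$. Put $\Sigma=\Ga-\frac12$. Then $\frac12K^{-1}H_D=Y-\Sigma$ and $\Sigma^2-\frac14K^{-2}E^2=-\Lambda(\Ga)$. Multiplying the first identity by its adjoint, we find
$$\tfrac14K^{-1}(H_D^2-E^2)K^{-1}=-\Lambda(\Ga)-\Sigma Y^*-Y\Sigma+YY^*,$$
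where $H_D^2$ is understood as a quadratic form on $H^2$. The right side has Hilbert--Schmidt norm $O(\CF^{1/2}+\CF)$. The upper left block of $H_D^2-E^2$ is the function $n=|D|^2-D_0^2$. Since $\int K(p)^{-2}K(q)^{-2}dk\gtrsim\jb\xi^{-4}$, we obtain $\|n\|_{H^{-2}}\ls\CF^{1/2}+\CF$.

Let $D_l=D_0+g_l$. The function
$$|D_l|^2-D_0^2=n-2\re(\overline{D_l}g_h)-|g_h|^2$$
has Fourier support in $|\xi|\le2$. By \eqref{lh} and the embedding $L^1\subset H^{-2}$, its $L^2$ norm is $O(\CF^{1/2}+\CF)$. Finally, $\big||D|-D_0\big|\le D_0^{-1}\big||D_l|^2-D_0^2\big|+|g_h|$.
\end{proof}

\section{Pair field estimates for linear Schr\"odinger flows}\label{sec:lin}

We write $\|F\|_{L^2_\kappa\mathcal Y}=\|e^{-\kappa t}F\|_{L^2(\R;\mathcal Y)}$.

\begin{proposition}\label{prop:lin}
Let $\kappa\ge1+8/a^2$ and $F\in L^2_\kappa\FS^2$.
\begin{enumerate}
\item[$(i)$] Let $S$ be as in \eqref{str}, and let $X=-i\int_{-\infty}^te^{-i(t-s)S}F(s)ds$. For $r_1,r_2\in[2,4]$,
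$$\|X\|_{L^2_\kappa(r_1)}\ls\kappa^{-1/4}\|F\|_{L^2_\kappa(r_2)'}.$$
\item[$(ii)$] Let $\alpha=-i\int_{-\infty}^te^{-i(t-s)A_a}F(s)ds$. Then $i\partial_t\alpha=A\alpha+\tau^*g+F$ for some $g\in L^2_\kappa L^2$. For $r_1,r_2\in[2,\frac{12}5]$,
$$\|\alpha\|_{L^2_\kappa(r_1)}+\|g\|_{L^2_\kappa L^{r_1}}\ls\kappa^{-1/4}\|F\|_{L^2_\kappa(r_2)'}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Multiply all functions by $e^{-\kappa t}$ and keep their names. Put $\theta_j=\theta(r_j)$.

\textbf{(Step 1. Free flows)} For $s>0$ let
$$\CR_sF=(S-i\partial_t-is)^{-1}F=i\int_{-\infty}^te^{-(s+iS)(t-t')}F(t')dt' ,$$
so that $X=-\CR_\kappa F$. The Cauchy--Schwarz inequality in $t'$, followed by H\"older's inequality and \eqref{str}, gives
$$\|\CR_sF\|_{L^2(r)}^2\le\frac1s\int_\R\int_0^\infty e^{-st}\|e^{-itS}F(t')\|_{(r)}^2\,dt\,dt'\ls s^{-2+2\theta(r)}\|F\|_{L^2\FS^2}^2 .$$
The adjoint $\CR_s^*$ obeys the same bound. By duality,
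\begin{equation}\label{half}
\|\CR_s\|_{L^2\FS^2\to L^2(r)}+\|\CR_s\|_{L^2(r)'\to L^2\FS^2}\ls s^{-1+\theta(r)} .
\end{equation}
We combine these two bounds through the identity
\begin{equation}\label{sq}
\CR_\kappa=-i\int_\kappa^\infty\CR_s^2\,ds .
\end{equation}
It shows that $\CR_\kappa$ maps $L^2(r_2)'$ to $L^2(r_1)$ with norm $O(\kappa^{-1+\theta_1+\theta_2})$. Since $\theta_j\le\frac38$, this proves $(i)$.

\textbf{(Step 2. The equation for the charge)} From now on $S=A$ and $\theta_j\le\frac18$. Let $\sigma$ be the time frequency, so that $i\partial_t$ becomes $\sigma$. Put $\zeta_s=\frac12|\xi|^2-\sigma-is$. The symbol of $\CR_s$ is $(2|k|^2+\zeta_s)^{-1}$.

For a.e.\ $\sigma$, the transform of $\alpha$ is $-(A_a-\sigma-i\kappa)^{-1}$ applied to the transform of $F$. So it lies in $\Dom(A_a)$, and we define the transform of $g$ as its charge. Now use the boundary condition and the identity
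$$\int\Big(\frac1{2|k|^2}-\frac1{2|k|^2+\zeta}\Big)\frac{dk}{(2\pi)^3}=\frac{\sqrt{\zeta/2}}{8\pi}.$$
They give
\begin{equation}\label{krein}
\alpha=-\CR_\kappa F-\CR_\kappa\tau^*g,\qquad\frac1{8\pi}\Big(\sqrt{\zeta_\kappa/2}-\frac1a\Big)g=\tau\CR_\kappa F .
\end{equation}
By the assumption on $\kappa$, the multiplier in front of $g$ has modulus $\gtrsim|\zeta_\kappa|^{1/2}$.

\textbf{(Step 3. The trace on the diagonal)} For $s\ge\kappa$,
$$\int\frac{dk}{|2|k|^2+\zeta_s|^2}\ls\frac{|\zeta_s|^{1/2}}s\le\frac1s\Big(\frac s\kappa\Big)^{1/2}|\zeta_\kappa|^{1/2}.$$
By Plancherel's theorem, $|\zeta_\kappa|^{-1/4}\tau\CR_s$ therefore maps $L^2\FS^2$ to $L^2L^2$ with norm $O((s/\kappa)^{1/4}s^{-1/2})$. With \eqref{half} and \eqref{sq} we get
$$\big\||\zeta_\kappa|^{-1/4}\tau\CR_\kappa F\big\|_{L^2L^2}\ls\int_\kappa^\infty\Big(\frac s\kappa\Big)^{1/4}s^{-3/2+\theta_2}ds\ \|F\|_{L^2(r_2)'}\ls\kappa^{-1/2+\theta_2}\|F\|_{L^2(r_2)'}.$$
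Hence, by \eqref{krein},
\begin{equation}\label{gX}
\big\||\zeta_\kappa|^{1/4}g\big\|_{L^2L^2}\ls\kappa^{-1/2+\theta_2}\|F\|_{L^2(r_2)'}.
\end{equation}
The same trace bound holds for $\CR_\kappa^*$. Its dual form is
$$\|\CR_\kappa\tau^*g\|_{L^2(r_1)}\ls\kappa^{-1/2+\theta_1}\big\||\zeta_\kappa|^{1/4}g\big\|_{L^2L^2}.$$
Together with \eqref{krein}, \eqref{gX} and Step 1, this proves the estimate for $\alpha$.

\textbf{(Step 4. Integrability of the charge)} The multiplier $\zeta_s^{-1}$ is the analogue of $\CR_s$ for $-\frac12\Delta$ on $\R^3$. As in Step 1, it maps $L^2L^2$ to $L^2L^{r_1}$ with norm $O(s^{-1+\theta_1})$. So $\varrho=\int_\kappa^\infty s^{-1/4}\zeta_s^{-1}ds$ maps between these spaces with norm $O(\kappa^{-1/4+\theta_1})$. On the other hand,
$$|\varrho|\ge\im\varrho=\int_\kappa^\infty\frac{s^{3/4}}{|\zeta_s|^2}ds\gtrsim|\zeta_\kappa|^{-1/4}.$$
Writing $g=\varrho(\varrho^{-1}g)$ and applying \eqref{gX} finishes the proof.
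\end{proof}

\section{Uniqueness for the BdG equation}\label{sec:uniq}

Let $\Ga$ be a solution. By \eqref{holder}, \eqref{six} and the embedding $H^{1/2}\subset L^3$, the term $N$ in \eqref{sys} belongs to $L^\infty_{\rm loc}\FS^2$. Denote by a subscript $\zeta$ the time average against a test function $\zeta$. Then \eqref{sys} gives $A\alpha_\zeta+\tau^*g_\zeta\in L^2$. No non-zero distribution of the form $\tau^*h$ is in $L^2$, so the charge of $\alpha_\zeta$ is $g_\zeta$. It follows that
$$i\partial_t\alpha=A_a\alpha+N_{12}.$$
Thus each block of $Q$ satisfies Duhamel's formula for a unitary group, with a source in $L^\infty_{\rm loc}\FS^2$. In particular $Q\in C(I;\FS^2)$ and $\frac d{dt}\|Q\|_2^2=2\im\jb{Q,N}$. Commutators of $Q$ with self-adjoint operators do not contribute, so
\begin{equation}\label{mass}
\frac d{dt}\|Q\|_2^2=2\im\jb{Q,[W_g,\Ga^\flat]}.
\end{equation}

\begin{proposition}\label{prop:uniq}
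Let $\Ga$ and $\Ga'$ be solutions on $[0,t_*]$ along which $\CN\le L$. Then
$$\sup_{0\le t\le t_*}\|\Ga(t)-\Ga'(t)\|_2\le C(L,t_*)\|\Ga(0)-\Ga'(0)\|_2 .$$
The same holds for negative times.
\end{proposition}

\begin{proof}
We denote differences by $\delta$. Then
$$\delta N=[H_0-H_*,\delta Q]+[W_{\delta g},\Ga^\flat]+[W_{\delta g},Q']+[W_g,\delta Q].$$
The first two terms have Hilbert--Schmidt norm $\ls\|\delta Q\|_2+\|\delta g\|_2$. Since $W_g$ is off-diagonal, \eqref{holder} gives
\begin{align*}
\|[W_{\delta g},Q']\|_{(12/5)'}&\ls\|\delta g\|_{L^{12/5}}\|Q'\|_{(6)},\\
\|[W_g,\delta Q]_{12}\|_{(12/5)'}&\ls\|g\|_{L^3}\big(\|\delta Q_{11}\|_{(4)}+\|\delta Q_{22}\|_{(4)}\big),\\
\|[W_g,\delta Q]_{jj}\|_{(4)'}&\ls\|g\|_{L^3}\|\delta\alpha\|_{(12/5)}.
\end{align*}
Let $\mathcal S$ be the $L^2_\kappa$ norm over $[0,t_*]$ of
$$\|\delta Q\|_2+\|\delta Q_{11}\|_{(4)}+\|\delta Q_{22}\|_{(4)}+\|\delta\alpha\|_{(12/5)}+\|\delta g\|_{L^2\cap L^{12/5}} .$$
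It is finite by \eqref{six}.

We apply Proposition \ref{prop:lin} to each block, with the following source. On $[0,t_*]$ it is the corresponding block of $\delta N$. On $[-1,0]$ it is $i$ times the linear evolution of the block of $\delta Q(0)$. Elsewhere it is zero. The resulting solution equals $\delta Q$ on $[0,t_*]$, and by \eqref{sys} its charge there is $\delta g$. Estimating the pieces of the source separately, we obtain
$$\mathcal S\le Ce^\kappa\|\delta Q(0)\|_2+C(L)\kappa^{-1/4}\mathcal S .$$
For large $\kappa=\kappa(L)$ this gives $\mathcal S\le C(L)\|\delta Q(0)\|_2$. Finally, as in \eqref{mass},
$$\frac d{dt}\|\delta Q\|_2^2=2\im\jb{\delta Q,[W_{\delta g},\Ga^\flat+Q']}.$$
By the bounds above, the integral of the right side over any subinterval of $[0,t_*]$ is at most $C(L,t_*)\mathcal S^2$. The argument is symmetric in time.
\end{proof}

\section{Global existence and stability: Proof of the main theorem}\label{sec:glob}

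\subsection{The regularized equation}
For small $\ep>0$ we consider
\begin{equation}\label{reg}
i\partial_t\Ga=[H_0+W,\Ga],\qquad W=\chi_\ep W_g,\qquad g=-b_\ep\tau\chi_\ep\alpha .
\end{equation}
This $g$ minimizes $\CF_\ep(Q_\bullet,\cdot)$. We denote the minimum by $\CF_\ep(\Ga)$, so that $\CF_\ep(\Ga)=\CH(\Ga)-b_\ep\|\tau\chi_\ep\alpha\|_2^2$.

\begin{lemma}\label{lem:reg}
Let $0\le\Ga(0)\le1$, $Q(0)\in\FS^2$ and $\CH(\Ga(0))<\infty$. Then \eqref{reg} has a global solution $\Ga(t)=U^\ep(t)\Ga(0)U^\ep(t)^*$, with $U^\ep$ unitary and $Q\in C(\R;\FS^2)$. It conserves $\CF_\ep$, and
\begin{equation}\label{massep}
\frac d{dt}\|Q\|_2^2=2\im\jb{Q,[W,\Ga^\flat]}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{(Step 1. Existence)} For fixed $\ep$, the map $Q\mapsto W$ is bounded from $\FS^2$ to $H^2(\R^6)$. So the equation $i\partial_tQ=[H_0,Q]+[W,\Ga_0+Q]$ is locally solvable in $\FS^2$. We have $\jb{Q,[W,\Pi_*]}=2i\im\jb{\tau\chi_\ep\alpha,g}=0$, which gives \eqref{massep}. By Gronwall's inequality the solution is global. We take for $U^\ep$ the propagator of $H_0+W(t)$.

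\textbf{(Step 2. One layer)} Fix $\lm$ with $M_\lm^{1/2}Q_\lm(0)\in\FS^2$. The projection $P=\II(\Ga(t)>\lm)$ evolves under $U^\ep$, so $i\partial_tQ_\lm=[H_0,Q_\lm]+[W,P]$, and the source is Hilbert--Schmidt. Let $J=1-2\Pi_\lm$, so that $JM_\lm=H_0-\nu$. Let $\Omega=\min(M_\lm,n)$ and $e_n=\|\Omega^{1/2}Q_\lm\|_2^2$.

From $P^2=P$ we get $[P,\Omega Q_\lm+Q_\lm\Omega]=[Q_\lm,J\Omega]$. Hence
$$e_n'=-i\Tr\big((\Omega Q_\lm+Q_\lm\Omega)[W,P]\big)=i\Tr\big(W[J\Omega,Q_\lm]\big)=-2\im\jb{J\Omega^{1/2}W,\Omega^{1/2}Q_\lm}.$$
Each trace here is that of a product of two Hilbert--Schmidt operators. It follows that $e_n^{1/2}$ grows by at most $C\jb\nu^{1/2}$ on a bounded time interval, with $C$ independent of $n$ and $\lm$. Letting $n\to\infty$ gives
$$\frac d{dt}\|M_\lm^{1/2}Q_\lm\|_2^2=\ell_\lm(W),\qquad\ell_\lm(W):=-2\im\jb{JM_\lm^{1/2}W,M_\lm^{1/2}Q_\lm}.$$

\textbf{(Step 3. Summing the layers)} If $W'$ is self-adjoint, smooth and of finite rank, then $\Tr W'Q_\lm$ is real. So $\ell_\lm(W')=-2\im\Tr(W'H_0Q_\lm)$, and
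$$\int_0^1\ell_\lm(W')d\lm=-2\im\jb{H_0W',Q}.$$
Both sides are continuous in $W'\in H^2(\R^6)$, so the identity holds for $W'=W$. Thus $\frac d{dt}\CH(\Ga)=-2\im\jb{H_0W,Q}$. On the other hand $\jb{W,[W,\Ga]}=0$, and therefore
$$\frac d{dt}\big(-b_\ep\|\tau\chi_\ep\alpha\|_2^2\big)=\jb{W,\partial_tQ}=2\im\jb{H_0W,Q}.$$
The two derivatives cancel.
\end{proof}

\subsection{Construction of a solution}\label{sec:constr}
Let $\Ga_\ini\in\CK$. Let $\Ga^\ep(t)$ solve \eqref{reg} with the data $V_\ep\Ga_\ini V_\ep^*$ of Lemma \ref{lem:dress}, and write $W^\ep$ and $g^\ep$ for its fields. Since $\CF_\ep(\Ga^\ep)$ is a minimum over $g$ and is conserved,
\begin{equation}\label{limsup}
\limsup_{\ep\to0}\CF_\ep(\Ga^\ep(t))\le\CF(\Ga_\ini).
\end{equation}
Put $z^\ep=(Q^\ep_\bullet-\chi_\ep B_{g^\ep},Q^\ep,g^\ep)$, so that $\CE_\ep(z^\ep)=\CF_\ep(\Ga^\ep)+C_1\|Q^\ep\|_2^2$. By \eqref{massep} and \eqref{equiv},
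$$\Big|\frac d{dt}\CE_\ep(z^\ep)\Big|\ls\|Q^\ep\|_2\|g^\ep\|_2\ls\CE_\ep(z^\ep).$$
With \eqref{FN} this gives
\begin{equation}\label{apriori}
\CE_\ep(z^\ep(t))\le Ce^{C|t|}\big(\CN(\Ga_\ini)+o(1)\big).
\end{equation}

\subsubsection{Convergence of the pair field}
For a Schwartz function $\psi$, the vectors $(H_0+W^\ep(t))\psi$ are bounded in $L^2$, locally uniformly in $t$. So the matrix elements of $\Ga^\ep(t)$ between Schwartz functions are equicontinuous. Along a sequence $\ep\to0$, we therefore have $Q^\ep(t)\rightharpoonup Q(t)$ in $\FS^2$ for every $t$.

By \eqref{squarep} and \eqref{apriori}, $Q^\ep+K_+^{-1}W^\ep$ is bounded in $H^1(\R^6)$. Hence any weak limit point $g(t)$ of $g^\ep(t)$ satisfies $Q(t)-B_{g(t)}\in H^1(\R^6)$. By Lemma \ref{lem:G}$(ii)$ this determines $g(t)$. Thus $g^\ep(t)\rightharpoonup g(t)$ in $L^2$ for every $t$. The bound on $\jb{g^\ep,\Theta_\ep g^\ep}$ and Lemma \ref{lem:G}$(i)$ show that $g\in L^\infty_{\rm loc}H^{1/2}$, and that $g^\ep(t)\to g(t)$ strongly in $L^2_{\rm loc}$.

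\subsubsection{Convergence of the state}
It follows that $W^\ep(t)\psi\to W_{g(t)}\psi$ in $L^2$ for every Schwartz function $\psi$ and every $t$. By equicontinuity, each subsequence of $U^\ep(t)v_0$ has a further subsequence that converges weakly for all $t$. The limit solves the equation of Lemma \ref{lem:U}, so it is $U_g(t)v_0$. Because $U_g(t)$ is unitary, $U^\ep(t)$ and its adjoint converge strongly.

Hence $\Ga^\ep(t)$ and all its layers converge strongly to $\Ga(t):=U_g(t)\Ga_\ini U_g(t)^*$ and its layers. By (W), $z^\ep(t)\rightharpoonup(Q_\bullet-B_g,Q,g)(t)$ in $\Y$. Then \eqref{lsc}, \eqref{FN} and \eqref{apriori} show that $\Ga(t)\in\CK$, that its field is $g(t)$, and that
\begin{equation}\label{growth}
\CN(\Ga(t))\le Ce^{C|t|}\CN(\Ga_\ini).
\end{equation}

\subsubsection{The boundary condition}
The block $\alpha^\ep$ satisfies $i\partial_t\alpha^\ep=A\alpha^\ep+\chi_\ep\tau^*g^\ep+N^\ep_{12}$, where $N^\ep$ is defined as in \eqref{sys} with $W^\ep$ and $Q^\ep$. Test this equation against $G_\ep h$, with $h$ a Schwartz function. Since $\tau\chi_\ep\alpha^\ep=-g^\ep/b_\ep$, we get
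$$(i\partial_t+m)\jb{G_\ep h,\alpha^\ep}=-\jb{\Theta_\ep h,g^\ep}+\jb{G_\ep h,N^\ep_{12}}.$$
All pairings are bounded locally uniformly in $t$, and the linear ones converge for each $t$.

The nonlinear terms have the form $\jb{e^{\ep\Delta/2}\,\overline{g^\ep}\,e^{\ep\Delta/2}G_\ep h,Q^\ep_{22}}$, or its mirror image in $y$. By Lemma \ref{lem:G}$(ii)$, $e^{\ep\Delta/2}G_\ep h\to Gh$ in $C_0(\R^3_x;L^2_y)$. Also $g^\ep(t)$ is bounded in $L^2$ and converges in $L^2_{\rm loc}$. So the left factor converges strongly in $\FS^2$, and we may pass to the limit:
\begin{equation}\label{charge}
\jb{Gh,(i\partial_t+m)\alpha-N_{12}}=-\jb{\Theta_0h,g}\qquad\text{as distributions in }t .
\end{equation}

Now let $\phi=\alpha_\zeta+Gg_\zeta$. By \eqref{sys}, $(A+m)\phi=((i\partial_t+m)\alpha-N_{12})_\zeta$. This belongs to $L^2$, because $N\in L^\infty_{\rm loc}\FS^2$ by \eqref{six}. Thus $\phi\in H^2(\R^6)$, and \eqref{charge} reads $\tau\phi=-\Theta_0g_\zeta$. Therefore $\alpha_\zeta\in\Dom(A_a)$, and $\Ga$ is a global solution. It is unique by Proposition \ref{prop:uniq}.

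\subsection{Conservation of the free energy}
Along the sequence chosen above, define the defect
$$d(t)=\limsup_{\ep\to0}\|Q^\ep(t)-Q(t)\|_2^2=\limsup_{\ep\to0}\|Q^\ep(t)\|_2^2-\|Q(t)\|_2^2 .$$
By \eqref{lsc}, \eqref{FN} and \eqref{limsup},
\begin{equation}\label{loss}
\CF(\Ga(t))\le\CF(\Ga_\ini)+C_1d(t).
\end{equation}
For each $t$, the commutators $[W^\ep,\Ga^\flat]$ converge weakly in $\FS^2$ to $[W_g,\Ga^\flat]$, and they are bounded locally uniformly in $t$. Subtract \eqref{mass} from \eqref{massep}, and use $d(0)=0$ and Fatou's lemma. For $|t|\le1$ this gives
$$d(t)\le C\Big|\int_0^td(s)^{1/2}ds\Big|,$$
where $C$ depends only on a bound for $\CN(\Ga_\ini)$. Since $d$ is bounded, it follows that $d(t)\le C^2t^2$.

By uniqueness, we may restart the construction from $\Ga(s)$ at any time $s$. Hence \eqref{loss} and \eqref{growth} give
$$\CF(\Ga(t))\le\CF(\Ga(s))+C|t-s|^2$$
for $s,t$ in any fixed compact interval with $|t-s|\le1$. Exchanging $s$ and $t$, we see that $\CF(\Ga(\cdot))$ has zero derivative everywhere. So it is constant.

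\subsection{Proof of Theorem \ref{main}}
Part $(i)$ was proved in Section \ref{sec:free}. In part $(ii)$, only continuity remains to be shown. Let $\Ga^n_\ini\to\Ga_\ini$ in $\CK$ and $t_n\to t$. By \eqref{growth}, Proposition \ref{prop:uniq} and the continuity of $Q$ in $\FS^2$, we have $\|\Ga^n(t_n)-\Ga(t)\|_2\to0$. The layers then converge strongly for every $\lm$ that is not an eigenvalue of $\Ga(t)$, and so for a.e.\ $\lm$. By \eqref{six} and Lemma \ref{lem:G}$(ii)$, $g^n(t_n)\rightharpoonup g(t)$ in $H^{1/2}$.

By (W), the triples $(Q_\bullet-B_g,Q,g)$ therefore converge weakly in $\X\times\FS^2\times H^{1/2}$. On this space, $\CE_0$ is the square of an equivalent Hilbert norm. Its values converge, by \eqref{FN} and the conservation law. So the convergence is strong, which proves $(ii)$.

Finally, $(iii)$ follows by applying \eqref{coer} to $\Ga(t)$ and using $\CF(\Ga(t))=\CF(\Ga_\ini)$. \qed

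\end{document}
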